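\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Quantitative regularity via a touching ball]{Quantitative regularity for the Navier-Stokes equations via a touching ball}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}
We give a short proof of the two main theorems of Barker and Prange on quantitative regularity for the three-dimensional Navier-Stokes equations, and we improve the constants in both.

First, near a singular point $(0,T^*)$ with $\|u\|_{L^\infty_tL^{3,\infty}_x}\leq M$, we show that
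$$\int_{B_0(R)}|u(x,t)|^3\,dx\geq \exp(-M^b)\log\frac{R}{\sqrt{T^*-t}},\qquad M^b\sqrt{T^*-t}\leq R\leq\sqrt{T^*},$$
where $b$ is universal. The earlier constant was doubly exponential in $M$. Second, we quantify Seregin's criterion with $\exp(M^b)$ time slices in place of a triply exponential number.

The proof applies one Carleman inequality, once, on a slowly shrinking ball that touches the set where the velocity concentrates. The weight is a polynomial, and the inequality is proved here. The only partial regularity result that we quote is the $\varepsilon$-regularity theorem of Caffarelli, Kohn and Nirenberg.

\vspace{0.3cm}
\noindent{\bf Keywords} Navier-Stokes equations, Type I blow-up, critical norms, Carleman inequality.

\vspace{0.3cm}
\noindent{\bf Mathematics Subject Classification (2020)} 35Q30, 35B44, 35B60, 35B65.

\section{Introduction}

We study solutions on $\R^3$ of the Navier-Stokes system
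\begin{equation}\label{e.nse}
\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=0,\qquad\nabla\cdot u=0.
\end{equation}
The scaling $u\mapsto\lambda u(\lambda x,\lambda^2t)$ preserves \eqref{e.nse}, as well as the spatial $L^3$ and $L^{3,\infty}$ norms. Escauriaza, Seregin and \v{S}ver\'ak \cite{ESS} proved that the $L^3$ norm cannot stay bounded up to a blow-up time, and Seregin \cite{Ser} proved that it tends to infinity. Both arguments use compactness. Tao \cite{Tao} found the first effective version: a bound $M$ in $L^\infty_tL^3_x$ gives a pointwise bound that is triply exponential in $M$. Barker and Prange \cite{BP} then obtained a local logarithmic blow-up rate at Type I singularities, and an effective form of Seregin's theorem.

We reprove these last two results by a shorter route. Estimate \eqref{e.BP} below is the conclusion of \cite[Theorem 1]{BP}, under the same hypotheses.

\begin{theorem}[local blow-up rate at a Type I singularity]\label{t.1}
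There are universal constants $b,M_0\geq1$ with the following property. Let $M\geq M_0$, and let $u\in L^\infty_{loc}([0,T^*);L^\infty(\R^3))$ be a mild solution of \eqref{e.nse} such that
\begin{enumerate}
\item $\|u\|_{L^\infty_tL^{3,\infty}_x(\R^3\times(0,T^*))}\leq M$;
\item $(0,T^*)$ is singular, that is, $u$ is unbounded on $Q_{(0,T^*)}(r)$ for all small $r>0$.
\end{enumerate}
Then, whenever $t<T^*$ and $M^b\sqrt{T^*-t}\leq R\leq\sqrt{T^*}$,
\begin{equation}\label{e.rate}
\int_{B_0(R)}|u(x,t)|^3\,dx\geq\exp(-M^b)\log\frac R{\sqrt{T^*-t}}.
\end{equation}
In particular, let $\delta\in(0,1)$ and $c(\delta,M,T^*):=\min\{(T^*)^{2/\delta},M^{-4b/\delta}\}$. Then for all $t\in(\max\{T^*/2,\,T^*-c(\delta,M,T^*)\},T^*)$,
\begin{equation}\label{e.BP}
\int_{B_0\big((T^*)^{\frac12}(T^*-t)^{\frac{1-\delta}2}\big)}|u(x,t)|^3\,dx\geq\frac{\log\big((T^*-t)^{-\delta/2}\big)}{\exp(\exp(M^{1025}))}.
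\end{equation}
\end{theorem}

The second result needs control of the solution at finitely many times only.

\begin{theorem}[regularity from bounds on time slices]\label{t.2}
Let $b,M_0$ be as above and $M\geq M_0$. Let $u$ be a finite-energy solution of \eqref{e.nse} on $\R^3\times[-1,0]$ that is smooth in $\R^3\times(-1,0)$. Suppose that $j\geq\exp(M^b)$ and that the times $-1\leq t_1<\dots<t_{j+1}<0$ satisfy
$$\|u(\cdot,t_k)\|_{L^3(\R^3)}\leq M\quad(k\leq j+1),\qquad \frac{t_{k+1}}{t_k}\leq M^{-b}\quad(k\leq j).$$
Then
\begin{equation}\label{e.slices}
\|u\|_{L^\infty(\R^3\times(t_{j+1}/4,\,0))}\leq M^{-23}(-t_{j+1})^{-\frac12}.
\end{equation}
\end{theorem}

In \cite[Theorem 2]{BP}, the bound \eqref{e.slices} is obtained, up to a universal factor, when
$$t_{k+1}/t_k<\exp(-2(M^\flat)^{1223}),\qquad j=\lceil\exp(\exp((M^\flat)^{1224}))\rceil+1.$$
Here $M^\flat=\exp(L_*M^5/2)$, with $L_*>0$ universal. For large $M$ these conditions imply ours, so Theorem \ref{t.2} contains that result. It also removes one exponential from Tao's bound.

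\begin{corollary}\label{c.tao}
Let $M\geq M_0$. If $u$ is a finite-energy solution on $\R^3\times[0,T]$ that is smooth in $\R^3\times(0,T)$, and $\|u(\cdot,t)\|_{L^3}\leq M$ for $0\leq t<T$, then
$$\|u(\cdot,t)\|_{L^\infty(\R^3)}\leq\exp(\exp(M^{b+1}))\,t^{-\frac12}\qquad(0<t<T).$$
\end{corollary}

These three statements are proved in Subsection \ref{s.proofs}.

\subsection{Comparison with earlier work}

We keep the outer structure of \cite{Tao} and \cite{BP}. At each scale, a Carleman inequality for the vorticity turns concentration in the past into $L^3$ mass in the present, and these masses are added over disjoint annuli. What changes is the argument at a single scale. In \cite{BP} it has four parts.
\begin{itemize}
\item[(i)] A quantified form of the local smoothing theorem of Jia and \v{S}ver\'ak \cite{JS} propagates vorticity concentration backward in time.
\item[(ii)] Subcritical existence theory and weak-strong uniqueness give an epoch of regularity.
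\item[(iii)] Pigeonholing gives an annulus of regularity, which may be exponentially far from the origin.
\item[(iv)] Two Carleman inequalities from \cite{Tao} are applied three times in all: unique continuation, backward uniqueness, and, after further pigeonholing, unique continuation again.
\end{itemize}
Later work refines this scheme. For instance, \cite{Ba25,BaPo} base local smoothing on a theorem of Kang, Miura and Tsai \cite{KMT}. Barker \cite{Ba25} also observes that the polynomial energy bound of \cite{BSS,Ba21} saves an exponential when only one time slice is controlled. The later proofs that we know of, including \cite{Ba22,Ba25,BaPo}, all retain (iv). The exponential lost in (iii) has been addressed under assumptions of approximate axial symmetry or spatial decay; see \cite{Pal} and \cite{Ba25}.

Our argument at a single scale runs as follows.
\begin{itemize}
\item[] {\bf 1) Concentration at one time.} We fix a time $\sigma$ in an epoch of regularity $[0,3\sigma]$, and let $Z$ be the set of points near which $u(\cdot,\sigma)$ has non-negligible energy. By the local energy identity and $\varepsilon$-regularity, $u$ stays regular off $Z$. This replaces (i), and the epoch itself comes directly from $\varepsilon$-regularity.
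\item[] {\bf 2) A touching ball.} The set $Z$ is covered by polynomially many balls of polynomial radius. Hence a very large ball, still of polynomial size and at polynomial distance, touches $Z$ without entering it. This replaces (iii). The contact point need not be the singular point.
\item[] {\bf 3) One Carleman inequality.} We enlarge the ball slightly and let it shrink in time. At time $\sigma$ it contains the contact point well inside. By time $3\sigma$ it has withdrawn from $Z$. So $u$ is regular in the whole region swept out, and one estimate on that region replaces (iv).
\end{itemize}

Steps 2) and 3), with the weight \eqref{e.weight}, are the contribution of this paper. The other ingredients are adapted from earlier work. Epochs of regularity go back to Leray \cite{Leray}. Lemma \ref{l.global} is Calder\'on's splitting \cite{Cal}, as used in \cite{BSS} and \cite[Lemma 1]{Ba21}; the latter paper also counts singular points with the resulting additive bound. Lemma \ref{l.local} is an elementary relative of the criteria in terms of initial data in \cite{CKN,KMT}. The commutator computation in Section \ref{s.carleman} is the usual one; compare \cite{EF}, \cite{ESS} and \cite[Lemma 4.1]{Tao}. Touching a set with a ball is familiar from Hopf's lemma and Holmgren's theorem, and weights whose level sets move in time are used to obtain lower bounds in \cite{EKPV}.

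\subsection{Remarks}
The exponent $b$ is effective. It depends on the constants in the $\varepsilon$-regularity theorem, and we have not tried to make it small. The logarithm in \eqref{e.rate} would be attained by a non-zero backward discretely self-similar solution with suitable decay, if one exists \cite{BP}.

\subsection{Outline of the paper}
Section \ref{s.main} states the estimate at one scale and deduces the theorems. Section \ref{s.proof} proves that estimate with two tools, the energy bounds of Section \ref{s.energy} and the Carleman inequality of Section \ref{s.carleman}. Appendix \ref{s.app} states the $\varepsilon$-regularity theorem and two elementary facts.

\subsection{Notation}\label{s.not}
We write $X\lesssim Y$ if $X\leq CY$ with $C$ universal, and ``$M$ large'' means that $M$ exceeds a universal constant. The ball of center $x$ and radius $r$ is $B_x(r)$, and $Q_{(x,t)}(r)=B_x(r)\times(t-r^2,t)$. We set $\|f\|_{L^{3,\infty}}=\sup_{\lambda>0}\lambda|\{|f|>\lambda\}|^{1/3}$ and $\|f\|_q=\|f\|_{L^q(\R^3)}$.

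A \emph{mild solution} on $[t_-,t_+)$ is a divergence-free field satisfying
$$u(t)=e^{(t-t_-)\Delta}u(t_-)-\int_{t_-}^te^{(t-s)\Delta}\mathbb P\nabla\cdot(u\otimes u)(s)\,ds,$$
where $\mathbb P$ is the Leray projector. We call it \emph{regular} if $u\in L^\infty(t_-,t';L^{10/3}\cap L^\infty)$ for all $t'<t_+$. It is classical that a regular solution is smooth for $t>t_-$, remains a regular solution when restarted at a later time, and solves \eqref{e.nse} with $p=\mathcal R_i\mathcal R_j(u_iu_j)$, where the $\mathcal R_i$ are the Riesz transforms; see \cite{LR,KNSS}. We always use this pressure, and we put
$$\omega:=\nabla\times u,\qquad\Theta:=|u|^{\frac{10}3}+|p|^{\frac53}.$$
A \emph{finite-energy solution} is a distributional solution in $C_wL^2\cap L^2\dot H^1$ that obeys the energy inequality from the initial time. Finally, we recall the Sobolev interpolation inequality
\begin{equation}\label{e.GN}
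\int_I\int_{\R^3}|f|^{\frac{10}3}\,dxdt\lesssim\Big(\sup_{t\in I}\|f\|_2^2+\int_I\|\nabla f\|_2^2\,dt\Big)^{\frac53}.
\end{equation}

\section{Main quantitative estimate}\label{s.main}

\subsection{The estimate at one scale}

\begin{proposition}[a large velocity leaves mass in an annulus]\label{p.main}
There are universal constants $K\geq1$ and $a\geq12$ such that the following holds for large $M$. Let $u$ be a regular solution on $[-1,0)$ with $\|u(\cdot,-1)\|_{L^{3,\infty}}\leq M$. Suppose that
$$|u(x_0,t_0)|>K\quad\text{for some }(x_0,t_0)\in B_0(1)\times[-\tfrac14,0).$$
Then, for every $t\in[-\frac14,0)$,
\begin{equation}\label{e.main}
\int_{1<|x|<M^a}|u(x,t)|^3\,dx\geq\exp(-M^a).
\end{equation}
\end{proposition}

\subsection{Proofs of the main results}\label{s.proofs}
We set $b:=4a$ and $\Lambda:=M^a$.

\begin{proof}[Proof of Theorem \ref{t.1}]
Since $L^{3,\infty}\cap L^\infty\subset L^{10/3}$, the solution is regular on $[t',T^*)$ for each $t'>0$. By continuity and Fatou's lemma, the bound (1) holds at every positive time. Put
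$$X:=\frac R{\sqrt{T^*-t}}\geq\Lambda^4,\qquad r_k:=2\Lambda^k\sqrt{T^*-t},\qquad n:=\Big\lfloor\frac{\log(X/2)}{\log\Lambda}\Big\rfloor\geq\frac{\log X}{2\log\Lambda}.$$
Then $r_n\leq R\leq\sqrt{T^*}$. For $0\leq k<n$, the function $r_ku(r_kx,T^*+r_k^2s)$ is a regular solution for $s\in[-1,0)$, with data of size at most $M$ in $L^{3,\infty}$. By (2), it is unbounded on $B_0(1)\times[-\frac14,0)$. The time $t$ corresponds to $s=-\frac14\Lambda^{-2k}$. Proposition \ref{p.main} therefore gives
$$\int_{r_k<|x|<r_{k+1}}|u(x,t)|^3\,dx\geq e^{-\Lambda}.$$
Summing over $k$ yields \eqref{e.rate}, because $e^{-\Lambda}/(2\log\Lambda)\geq e^{-\Lambda^4}$.

For \eqref{e.BP}, take $R=(T^*)^{\frac12}(T^*-t)^{\frac{1-\delta}2}$. The definition of $c(\delta,M,T^*)$ ensures that $R\leq\sqrt{T^*}$ and
$$X=(T^*)^{\frac12}(T^*-t)^{-\frac\delta2}\geq(T^*-t)^{-\frac\delta4}\geq M^b.$$
Thus \eqref{e.rate} applies, with $\log X\geq\frac12\log((T^*-t)^{-\delta/2})$. It remains to note that $2\exp(M^b)\leq\exp(\exp(M^{1025}))$ for large $M$.
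\end{proof}

\begin{proof}[Proof of Theorem \ref{t.2}]
By Lemma \ref{l.fe}, $u$ is regular on $[t_k,0)$ for $k\geq2$. Put $r_k:=\sqrt{-t_k}$, so that $r_k\geq\Lambda^2r_{k+1}$. Suppose that $|u(x_0,t_0)|>M^{-23}/r_{j+1}$ for some $x_0\in\R^3$ and $t_0\in(t_{j+1}/4,0)$. For $2\leq k\leq j$ and large $M$, we have
$$r_k|u(x_0,t_0)|>\Lambda^2M^{-23}\geq K,$$
and both $t_0/r_k^2$ and $t_{j+1}/r_k^2$ lie in $[-\frac14,0)$. Applying Proposition \ref{p.main} to $r_ku(x_0+r_kx,r_k^2s)$, we get
$$\int_{r_k<|x-x_0|<\Lambda r_k}|u(x,t_{j+1})|^3\,dx\geq e^{-\Lambda}.$$
These annuli are disjoint, so $(j-1)e^{-\Lambda}\leq M^3$. For large $M$ this contradicts $j\geq\exp(\Lambda^4)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.tao}]
Rescale and translate $[0,t]$ to $[-1,0]$. Apply Theorem \ref{t.2} with $t_k=-M^{-b(k-1)}$ and $j=\lceil\exp(M^b)\rceil$. By continuity, the rescaled solution is bounded at time $0$ by $M^{bj/2}\leq\exp(\exp(M^{b+1}))$.
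\end{proof}

\section{Proof of the main quantitative estimate}\label{s.proof}

We prove Proposition \ref{p.main}. Throughout, $M$ is large and
$$N:=M^{66},\qquad\sigma:=N^{-1},\qquad R:=N^3.$$
By Lemma \ref{l.global}, the quantity $E:=\int_{-1}^0\int_{\R^3}\Theta\,dxdt$ satisfies $E\lesssim M^{10}$. In particular, $20E\leq N$.

\smallskip
\noindent{\bf Step 1: an epoch of regularity.}
The function
$$s\mapsto\int_{\R^3}\Theta(x,s)\,dx+\frac1\sigma\int_{s-2\sigma}^{s+2\sigma}\int_{\R^3}\Theta\,dxdt$$
has integral at most $5E$ over $(-\frac34,-\frac12)$. Hence it is at most $20E$ at some point $s$ of this interval. \emph{We translate time so that this point becomes $\sigma$.} The final time $0$ becomes some $\tau\in(\frac12,1)$, and $[-\frac14,0)$ becomes an interval $J\subset[\frac14,\tau)$. We now have
\begin{equation}\label{e.choice}
\int_{\R^3}\Theta(x,\sigma)\,dx\leq N,\qquad\int_{-\sigma}^{3\sigma}\int_{\R^3}\Theta\,dxdt\lesssim M^{10}\sigma=M^{-1}\sigma^{\frac56}.
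\end{equation}
So the $\varepsilon$-regularity criterion \eqref{e.eps} applies with $r=\sqrt\sigma$ at every point of $\R^3\times[0,3\sigma]$. It gives
\begin{equation}\label{e.epoch}
|\nabla^ku|\lesssim\sigma^{-\frac{k+1}2}\quad\text{on }\R^3\times[0,3\sigma],\qquad0\leq k\leq3.
\end{equation}

\smallskip
\noindent{\bf Step 2: regularity off the concentration set.}
Define the closed set
$$Z:=\Big\{x\in\R^3:\ \int_{B_x(2R)}|u(y,\sigma)|^2\,dy\geq\sigma\Big\}.$$
Let $x\notin Z$. Since $NR^{-7/10}\leq\sigma$, Lemma \ref{l.local} gives $\int_\sigma^\tau\int_{B_x(1)}\Theta\lesssim\sigma^{5/3}$. For $3\sigma\leq t<\tau$, put $r=\sqrt{t-\sigma}$. Then $2t/3\leq r^2\leq1$ and
$$r^{-\frac53}\int_{Q_{(x,t)}(r)}\Theta\lesssim\sigma^{\frac56},$$
so \eqref{e.eps} applies again. Together with \eqref{e.epoch}, this provides a universal $C_1\geq1$ such that, for $0\leq k\leq3$ and $0<t<\tau$,
\begin{equation}\label{e.reg}
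|\nabla^ku(x,t)|\leq C_1t^{-\frac{k+1}2}\qquad\text{if }t\leq3\sigma\text{ or }x\notin Z.
\end{equation}
We choose $K:=2C_1$. Since $J\subset[\frac14,\tau)$, the hypothesis of the proposition and \eqref{e.reg} force
\begin{equation}\label{e.x0}
x_0\in Z\cap B_0(1).
\end{equation}
The vorticity solves $\partial_t\omega-\Delta\omega=\omega\cdot\nabla u-u\cdot\nabla\omega$. So wherever \eqref{e.reg} holds, $\omega$ satisfies the hypotheses \eqref{e.hyp} of the Carleman inequality with $A:=2C_1$. We fix the universal exponent $m:=32A^2$ of Lemma \ref{l.carleman}.

\smallskip
\noindent{\bf Step 3: a ball touching the concentration set.}
Set
$$L:=N^{m+8},\qquad\rho(t):=L\Big(1-\frac{t^{m+1}}{m+1}\Big)^{\frac12}\quad(0\leq t\leq1),\qquad\ell:=\rho(2\sigma).$$
The function $\rho$ is decreasing and $L/2\leq\rho\leq L$. For $t\geq\sigma$ we have $-\rho'=L^2t^m/(2\rho)\geq L\sigma^m/2$. Hence
\begin{equation}\label{e.margin}
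\rho(\sigma)\geq\ell+\tfrac12N^7,\qquad\rho(3\sigma)\leq\ell-\tfrac12N^7.
\end{equation}

For $x\in Z$, H\"older's inequality gives
$$\int_{B_x(2R)}|u(y,\sigma)|^{\frac{10}3}\,dy\gtrsim\sigma^{\frac53}R^{-2}=N^{-\frac{23}3}.$$
By \eqref{e.choice}, any subset of $Z$ whose points are more than $4R$ apart has fewer than $N^9$ elements. Now consider the points $(3iL,0,0)$ with $1\leq i\leq\lceil N^9\rceil$. If each were within distance $L$ of $Z$, we would find $\lceil N^9\rceil$ points of $Z$ at mutual distances at least $L>4R$. So one of them is at distance more than $L\geq\ell$ from $Z$. On the other hand, $\dist(0,Z)<1$ by \eqref{e.x0}. The intermediate value theorem, on the segment joining that point to the origin, gives $z\in\R^3$ and $x_*\in Z$ with
\begin{equation}\label{e.touch}
\dist(z,Z)=|z-x_*|=\ell,\qquad\ell-1\leq|z|\leq6N^9L.
\end{equation}
The lower bound on $|z|$ comes from $|z-x_0|\geq\ell$.

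\smallskip
\noindent{\bf Step 4: vorticity near the contact point.}
As $x_*\in Z$, there is $y\in B_{x_*}(2R)$ with $|u(y,\sigma)|\gtrsim\sigma^{1/2}R^{-3/2}=N^{-5}$. By \eqref{e.choice} and H\"older's inequality, the mean of $|u(\cdot,\sigma)|$ over $B_y(N^6)$ is $\lesssim(N/N^{18})^{3/10}=N^{-51/10}$, which is much smaller. Lemma \ref{l.mean} therefore gives $y'\in B_y(N^6)$ with $|\omega(y',\sigma)|\gtrsim N^{-11}$.

By \eqref{e.epoch} and the vorticity equation, $|\nabla\omega|+|\partial_t\omega|\lesssim N^2$ on $\R^3\times[0,3\sigma]$. Thus $|\omega|\geq N^{-12}$ on the cylinder $\mathcal C:=B_{y'}(N^{-14})\times(\sigma-N^{-14},\sigma)$, and
\begin{equation}\label{e.conc}
\iint_{\mathcal C}|\omega|^2\,dxdt\geq N^{-80},\qquad\mathcal C\subset B_z(\ell+2N^6)\times(\tfrac\sigma2,\sigma).
\end{equation}

\smallskip
\noindent{\bf Step 5: the Carleman inequality.}
Fix $T\in J$, and let
$$\Omega:=\{(x,t):\ 0<t\leq T,\ |x-z|<\rho(t)\},\qquad\varphi:=t^m\big(\rho(t)^2-|x-z|^2\big).$$
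If $(x,t)\in\Omega$ and $t\geq3\sigma$, then $|x-z|<\ell$ by \eqref{e.margin}, so $x\notin Z$. Thus \eqref{e.reg} holds throughout $\Omega$, and Lemma \ref{l.carleman} applies with center $z$.

On $\mathcal C$ we have $\rho(t)-|x-z|\geq1$, by \eqref{e.margin} and \eqref{e.conc}. Consequently
$$\varphi\geq(\sigma/2)^mL/2=2^{-m-1}N^8\geq N\quad\text{on }\mathcal C.$$
The Carleman inequality \eqref{e.carleman} and \eqref{e.conc} now give
$$N^{-80}e^{2N}\lesssim L^7\Big(1+e^{2L^2}\sup_{B_z(\rho(T))}|\omega(\cdot,T)|^2\Big).$$
Since $L$ is a fixed power of $N$ and $N$ is large, there must be a point $x_1\in B_z(\rho(T))$ with
\begin{equation}\label{e.final}
|\omega(x_1,T)|\geq e^{-L^2}.
\end{equation}

\smallskip
\noindent{\bf Step 6, conclusion: from the vorticity to the velocity.}
By \eqref{e.margin}, $B_{x_1}(1)\subset B_z(\ell-2)$. By \eqref{e.touch}, this ball avoids $Z$ and lies in $\{1<|x|<7N^9L\}$. In particular, \eqref{e.reg} gives $|\nabla\omega(\cdot,T)|\lesssim1$ on $B_{x_1}(1)$.

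Let $\xi:=\omega(x_1,T)/|\omega(x_1,T)|$ and $\eta:=ce^{-L^2}$, with $c>0$ small and universal. By \eqref{e.final}, $\xi\cdot\omega(\cdot,T)\geq\frac12e^{-L^2}$ on $B_{x_1}(\eta)$. Choose $0\leq\psi\in C_c^\infty(B_{x_1}(\eta))$ with $\int\psi=1$ and $\|\nabla\psi\|_{3/2}\lesssim\eta^{-2}$. Then
$$\tfrac12e^{-L^2}\leq\int\omega(x,T)\cdot\psi\xi\,dx=\int u(x,T)\cdot\nabla\times(\psi\xi)\,dx\lesssim\eta^{-2}\|u(\cdot,T)\|_{L^3(B_{x_1}(\eta))}.$$
It follows that
$$\int_{1<|x|<7N^9L}|u(x,T)|^3\,dx\gtrsim e^{-9L^2}.$$
Take $a:=66(2m+17)$, so that $M^a=NL^2$. Since $T\in J$ was arbitrary, this proves \eqref{e.main} for large $M$.\qed

\section{Main tool 1: energy estimates}\label{s.energy}

\begin{lemma}[global bound]\label{l.global}
If $u$ is a regular solution on $[-1,0)$ and $\|u(\cdot,-1)\|_{L^{3,\infty}}\leq M$ with $M\geq1$, then $\int_{-1}^0\int_{\R^3}\Theta\,dxdt\lesssim M^{10}$.
\end{lemma}

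\begin{proof}
Write $u(\cdot,-1)=f+g$, where $g$ is the part on which $|u(\cdot,-1)|\leq M^{-3}$. Integrating the distribution function gives
$$\|f\|_2^2\lesssim M^6,\qquad\|g\|_4\lesssim1,\qquad\|g\|_{10/3}^{10/3}\lesssim M^2.$$
Hence $h:=e^{(t+1)\Delta}\mathbb Pg$ satisfies
$$\|h\|_4\lesssim1,\qquad\|h\|_\infty\lesssim(t+1)^{-\frac38},\qquad\|h\|_{10/3}^{10/3}\lesssim M^2.$$
The difference $v:=u-h$ is the mild solution of the Stokes system with data $\mathbb Pf\in L^2$ and force $-\nabla\cdot(u\otimes u)$. Since $u\otimes u\in L^2(\R^3\times(-1,t'))$ for all $t'<0$, it obeys the energy equality. Moreover $\int u_jv_i\partial_jv_i=0$, because $u$ is bounded and divergence-free. Therefore
$$\frac d{dt}\|v\|_2^2+2\|\nabla v\|_2^2=2\int h_iu_j\partial_jv_i\,dx\leq\|\nabla v\|_2^2+2\|h\|_\infty^2\|v\|_2^2+2\|h\|_4^4.$$
As $\int_{-1}^0\|h\|_\infty^2\,dt\lesssim1$, Gronwall's lemma gives $\sup_t\|v\|_2^2+\int_{-1}^0\|\nabla v\|_2^2\,dt\lesssim M^6$. By \eqref{e.GN} and the bound on $h$, we get $\iint|u|^{10/3}\lesssim M^{10}$. The Calder\'on-Zygmund inequality gives the same bound for $\iint|p|^{5/3}$.
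\end{proof}

\begin{lemma}[small local energy persists]\label{l.local}
Let $u$ be a regular solution on $[\sigma,\tau)$, where $\tau-\sigma\leq1$. Assume that $\int_\sigma^\tau\int_{\R^3}\Theta\leq N$ with $N\geq1$. Then, for all $x\in\R^3$ and $R\geq2$,
$$\int_\sigma^\tau\int_{B_x(1)}\Theta\,dydt\lesssim\Big(\int_{B_x(2R)}|u(y,\sigma)|^2\,dy+NR^{-\frac7{10}}\Big)^{\frac53}.$$
\end{lemma}

\begin{proof}
Take $x=0$, and let $Y$ denote the quantity in parentheses. Choose $\zeta\in C_c^\infty(B_0(2R))$ with $0\leq\zeta\leq1$, $\zeta=1$ on $B_0(R)$, and $|\nabla^k\zeta|\lesssim R^{-k}$ for $k=1,2$. The local energy identity reads
$$\frac d{dt}\int\zeta^2|u|^2+2\int\zeta^2|\nabla u|^2=\int|u|^2\Delta(\zeta^2)+\int(|u|^2+2p)\,u\cdot\nabla(\zeta^2).$$
On $B_0(2R)\times(\sigma,\tau)$, H\"older's inequality gives
$$R^{-2}\iint|u|^2\lesssim R^{-\frac45}N^{\frac35},\qquad R^{-1}\iint(|u|^3+|p||u|)\lesssim R^{-\frac7{10}}N^{\frac9{10}}.$$
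Thus $\sup_t\|\zeta u\|_2^2+\int_\sigma^\tau\|\nabla(\zeta u)\|_2^2\,dt\lesssim Y$, and \eqref{e.GN} yields $\iint|\zeta u|^{10/3}\lesssim Y^{5/3}$.

Next write $p=p_1+p_2$ with $p_1=\mathcal R_i\mathcal R_j(\zeta^2u_iu_j)$. The Calder\'on-Zygmund inequality gives $\iint|p_1|^{5/3}\lesssim Y^{5/3}$. On $B_0(1)$,
$$|p_2(\cdot,t)|\lesssim\int_{|y|\geq R}\frac{|u(y,t)|^2}{|y|^3}\,dy\lesssim R^{-\frac95}\|u(\cdot,t)\|_{10/3}^2.$$
Hence $\int_\sigma^\tau\int_{B_0(1)}|p_2|^{5/3}\lesssim NR^{-3}\leq Y^{5/3}$.
\end{proof}

\section{Main tool 2: a Carleman inequality on a shrinking ball}\label{s.carleman}

The factor $t^m$ in the weight below has two roles. It vanishes at $t=0$, so no initial term appears. Its growth also supplies enough convexity to allow the ball to shrink and to absorb large lower-order terms.

\begin{lemma}[Carleman inequality]\label{l.carleman}
Let $A\geq1$, $m=32A^2$, $L\geq1$ and $0<T\leq1$. Define
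\begin{equation}\label{e.weight}
\rho(t)=L\Big(1-\frac{t^{m+1}}{m+1}\Big)^{\frac12},\qquad\varphi(x,t)=t^m\big(\rho(t)^2-|x|^2\big),
\end{equation}
and $\Omega=\{(x,t):0<t\leq T,\ |x|<\rho(t)\}$. Let $\omega:\Omega\to\R^3$ be smooth, with
\begin{equation}\label{e.hyp}
|\partial_t\omega-\Delta\omega|\leq A\Big(\frac{|\omega|}t+\frac{|\nabla\omega|}{\sqrt t}\Big),\qquad|\omega|\leq\frac At,\qquad|\nabla\omega|\leq\frac A{t^{3/2}}.
\end{equation}
Then
\begin{equation}\label{e.carleman}
\iint_{\Omega\cap\{\varphi\geq2\}}e^{2\varphi}|\omega|^2\,dxdt\leq C(A)L^7\Big(1+e^{2L^2}\sup_{B_0(\rho(T))}|\omega(\cdot,T)|^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
In this proof, implicit constants may depend on $A$. Fix a smooth $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put
$$w:=\chi(\varphi)e^\varphi\omega,\qquad F:=e^\varphi(\partial_t-\Delta)(e^{-\varphi}w).$$
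Extended by zero, $w$ is smooth on $\R^3\times(0,T]$. It is supported in $\{\varphi\geq1\}$, which is a compact subset of $\Omega$. In particular, $w$ vanishes for small $t$.

\smallskip
\noindent{\bf Step 1: a differential inequality.}
Write $d:=\rho(t)^2-|x|^2$, so that $\partial_td=-L^2t^m$ and $\nabla\varphi=-2t^mx$. Then $F=\partial_tw-\mathcal Aw-\mathcal Sw$, where
$$\mathcal A=4t^m\big(x\cdot\nabla+\tfrac32\big),\qquad\mathcal S=\Delta+V,$$
$$V=\partial_t\varphi+|\nabla\varphi|^2=mt^{m-1}d+t^{2m}(4|x|^2-L^2).$$
Let $\langle\cdot,\cdot\rangle$ be the inner product of $L^2(\R^3)$, and set
$$D(t):=-\langle\mathcal Sw,w\rangle=\int(|\nabla w|^2-V|w|^2)\,dx.$$
Since $\mathcal S$ is symmetric,
$$D'=-2\langle\mathcal Sw,F+\mathcal Sw\rangle-2\langle\mathcal Sw,\mathcal Aw\rangle-\int\partial_tV|w|^2\,dx.$$
The first term on the right is at most $\frac12\|F\|_2^2$. Integration by parts gives
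$$-2\langle\mathcal Sw,\mathcal Aw\rangle=8t^m\|\nabla w\|_2^2+4t^m\int(x\cdot\nabla V)|w|^2\,dx.$$
Therefore
\begin{equation}\label{e.D}
t^{\frac m2}\big(t^{-\frac m2}D\big)'+\Big(\frac m{2t}-8t^m\Big)\|\nabla w\|_2^2+\int W|w|^2\,dx\leq\frac12\|F\|_2^2,
\end{equation}
where $W:=\partial_tV-4t^mx\cdot\nabla V-\frac m{2t}V$.

\smallskip
\noindent{\bf Step 2: positivity.}
We compute
\begin{align*}
\partial_tV&=m(m-1)t^{m-2}d+mt^{2m-1}(8|x|^2-3L^2),\\
x\cdot\nabla V&=(8t^{2m}-2mt^{m-1})|x|^2,\\
W&=m\big(\tfrac m2-1\big)t^{m-2}d+t^{2m-1}\big[(14m-32t^{m+1})|x|^2-\tfrac52mL^2\big].
\end{align*}
Recall that $m\geq32$ and $t\leq1$. On $\Omega$ we have $d>0$ and $|x|^2=\rho^2-d\geq\frac12L^2-d$. The bracket is thus at least $13m|x|^2-\frac52mL^2\geq4mL^2-13md$. Using $t^{2m-1}\leq t^{m-2}$ and $|\nabla\varphi|^2\leq4L^2t^{2m}$, we obtain
$$W\geq m\big(\tfrac m2-14\big)t^{m-2}d+4mL^2t^{2m-1}\geq m\Big(\frac\varphi{t^2}+\frac{|\nabla\varphi|^2}t\Big).$$
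Also $\frac m{2t}-8t^m\geq\frac m{4t}$. Since $\varphi\geq1$ on the support of $w$, and $m/4=8A^2$, inequality \eqref{e.D} implies
\begin{equation}\label{e.H}
t^{\frac m2}\big(t^{-\frac m2}D\big)'+8A^2\int H\,dx\leq\frac12\|F\|_2^2,
\end{equation}
where
$$H:=\frac{|w|^2}{t^2}+\frac{|\nabla w|^2}t+\frac{|\nabla\varphi|^2|w|^2}t.$$

\smallskip
\noindent{\bf Step 3: absorption.}
We have
\begin{align*}
F&=e^\varphi\chi(\varphi)(\partial_t-\Delta)\omega+e^\varphi\big[\omega\,(\partial_t-\Delta)(\chi(\varphi))-2\chi'(\varphi)\nabla\varphi\cdot\nabla\omega\big],\\
e^\varphi\chi(\varphi)\nabla\omega&=\nabla w-w\otimes\nabla\varphi-e^\varphi\chi'(\varphi)\,\omega\otimes\nabla\varphi.
\end{align*}
By the first inequality in \eqref{e.hyp},
$$|F|\leq A\Big(\frac{|w|}t+\frac{|\nabla w|}{\sqrt t}+\frac{|\nabla\varphi||w|}{\sqrt t}\Big)+G,$$
where $G$ collects the terms containing a derivative of $\chi$. These are supported in $\{1\leq\varphi\leq2\}$, where $e^\varphi\leq e^2$. So the other two bounds in \eqref{e.hyp} give
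$$G\lesssim\Big(|\partial_t\varphi|+|\Delta\varphi|+|\nabla\varphi|^2+\frac{|\nabla\varphi|}{\sqrt t}\Big)|\omega|+|\nabla\varphi||\nabla\omega|\lesssim L^2t^{m-2}.$$
Hence $\iint t^{-m/2}G^2\lesssim L^7$. We insert $\frac12|F|^2\leq2A^2H+2G^2$ into \eqref{e.H}, multiply by $t^{-m/2}$ and integrate over $(0,T)$. Since $D$ vanishes for small $t$ and $-D(T)\leq\int V|w|^2(x,T)\,dx$, we get
$$\iint t^{-\frac m2}H\,dxdt\leq C(A)L^7+T^{-\frac m2}\int V|w|^2(x,T)\,dx.$$
On $\Omega$ we have $V\leq(m+4)L^2t^{m-1}$ and $\varphi\leq L^2$. The last term is therefore at most $C(A)L^5e^{2L^2}\sup_{B_0(\rho(T))}|\omega(\cdot,T)|^2$. Finally, $t^{-m/2}H\geq|w|^2=e^{2\varphi}|\omega|^2$ on $\{\varphi\geq2\}$. This proves \eqref{e.carleman}.
\end{proof}

\appendix
\section{Auxiliary results}\label{s.app}

The following theorem is from \cite{CKN}. For the form with derivatives, see \cite[Proposition 2.1]{NRS} or \cite[Lemma 2.2]{ESS}.

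\begin{proposition}[$\varepsilon$-regularity]\label{p.ckn}
There are universal constants $\varepsilon_0,C_0>0$ with the following property. If $(u,p)$ is a suitable weak solution of \eqref{e.nse} in $Q_{(x,t)}(r)$ and
$$r^{-2}\int_{Q_{(x,t)}(r)}\big(|u|^3+|p|^{\frac32}\big)\leq\varepsilon_0,$$
then $|\nabla^ku|\leq C_0r^{-k-1}$ in $Q_{(x,t)}(r/2)$ for $0\leq k\leq3$.
\end{proposition}

We apply this only when $u$ is smooth in a neighborhood of the closed cylinder, so suitability is automatic. By H\"older's inequality and continuity, there is then a universal $\varepsilon_1>0$ such that
\begin{equation}\label{e.eps}
r^{-\frac53}\int_{Q_{(x,t)}(r)}\Theta\leq\varepsilon_1\quad\Longrightarrow\quad|\nabla^ku(x,t)|\leq C_0r^{-k-1}\quad(0\leq k\leq3).
\end{equation}

\begin{lemma}\label{l.fe}
A finite-energy solution on $\R^3\times[-1,0]$ that is smooth in $\R^3\times(-1,0)$ is a regular solution on $[t',0)$ for every $t'\in(-1,0)$.
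\end{lemma}

\begin{proof}
Finite-energy solutions satisfy Duhamel's formula, and their pressure can be taken to be $\mathcal R_i\mathcal R_j(u_iu_j)$; see \cite[Chapter 11]{LR}. By \eqref{e.GN} and the Calder\'on-Zygmund inequality, $\Theta\in L^1(\R^3\times(-1,0))$. So \eqref{e.eps}, with $r^2=(t'+1)/2$, bounds $u$ for $t'\leq t<0$ and all sufficiently large $|x|$. By continuity, $u$ is then bounded on $\R^3\times[t',t'']$ for each $t''<0$. Interpolation with the $L^2$ bound gives the $L^{10/3}$ bound.
\end{proof}

\begin{lemma}\label{l.mean}
If $u$ is smooth and divergence-free on $\R^3$, and $\omega=\nabla\times u$, then
$$|u(y)|\leq\frac1{|B_y(r)|}\int_{B_y(r)}|u|\,dx+r\sup_{B_y(r)}|\omega|.$$
\end{lemma}

\begin{proof}
Let $\bar u(s)$ be the mean of $u$ over $\partial B_y(s)$, and let $\nu$ be the outer normal. Since $\Delta u=-\nabla\times\omega$,
$$\bar u'(s)=\frac1{4\pi s^2}\int_{B_y(s)}\Delta u=-\frac1{4\pi s^2}\int_{\partial B_y(s)}\nu\times\omega.$$
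Thus $|u(y)-\bar u(s)|\leq r\sup_{B_y(r)}|\omega|$ for $s<r$. Averaging in $s$ with weight $s^2$ gives the claim.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Ba21} T. Barker, Higher integrability and the number of singular points for the Navier-Stokes equations with a scale-invariant bound, arXiv:2111.14776.

\bibitem{Ba22} T. Barker, Localized quantitative estimates and potential blow-up rates for the Navier-Stokes equations, arXiv:2209.15627.

\bibitem{Ba25} T. Barker, Quantitative classification of potential Navier-Stokes singularities beyond the blow-up time, arXiv:2510.20757.

\bibitem{BaPo} T. Barker and H. Popkin, Quantitative estimates for the forced Navier-Stokes equations and applications, arXiv:2602.09951.

\bibitem{BP} T. Barker and C. Prange, Quantitative regularity for the Navier-Stokes equations via spatial concentration, \emph{Comm. Math. Phys.} 385 (2021). Theorem numbers refer to arXiv:2003.06717.

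\bibitem{BSS} T. Barker, G. Seregin and V. \v{S}ver\'ak, On stability of weak Navier-Stokes solutions with large $L^{3,\infty}$ initial data, \emph{Comm. Partial Differential Equations} 43 (2018).

\bibitem{CKN} L. Caffarelli, R. Kohn and L. Nirenberg, Partial regularity of suitable weak solutions of the Navier-Stokes equations, \emph{Comm. Pure Appl. Math.} 35 (1982).

\bibitem{Cal} C. P. Calder\'on, Existence of weak solutions for the Navier-Stokes equations with initial data in $L^p$, \emph{Trans. Amer. Math. Soc.} 318 (1990).

\bibitem{EF} L. Escauriaza and F. J. Fern\'andez, Unique continuation for parabolic operators, \emph{Ark. Mat.} 41 (2003).

\bibitem{EKPV} L. Escauriaza, C. E. Kenig, G. Ponce and L. Vega, On uniqueness properties of solutions of Schr\"odinger equations, \emph{Comm. Partial Differential Equations} 31 (2006).

\bibitem{ESS} L. Escauriaza, G. Seregin and V. \v{S}ver\'ak, $L_{3,\infty}$-solutions of the Navier-Stokes equations and backward uniqueness, \emph{Russian Math. Surveys} 58 (2003).

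\bibitem{JS} H. Jia and V. \v{S}ver\'ak, Local-in-space estimates near initial time for weak solutions of the Navier-Stokes equations and forward self-similar solutions, \emph{Invent. Math.} 196 (2014).

\bibitem{KMT} K. Kang, H. Miura and T.-P. Tsai, An $\epsilon$-regularity criterion and estimates of the regular set for Navier-Stokes flows in terms of initial data, arXiv:2006.13145.

\bibitem{KNSS} G. Koch, N. Nadirashvili, G. Seregin and V. \v{S}ver\'ak, Liouville theorems for the Navier-Stokes equations and applications, \emph{Acta Math.} 203 (2009).

\bibitem{LR} P. G. Lemari\'e-Rieusset, \emph{Recent developments in the Navier-Stokes problem}, Chapman \& Hall/CRC, 2002.

\bibitem{Leray} J. Leray, Sur le mouvement d'un liquide visqueux emplissant l'espace, \emph{Acta Math.} 63 (1934).

\bibitem{NRS} J. Ne\v{c}as, M. R\r{u}\v{z}i\v{c}ka and V. \v{S}ver\'ak, On Leray's self-similar solutions of the Navier-Stokes equations, \emph{Acta Math.} 176 (1996).

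\bibitem{Pal} S. Palasek, Improved quantitative regularity for the Navier-Stokes equations in a scale of critical spaces, arXiv:2101.08586.

\bibitem{Ser} G. Seregin, A certain necessary condition of potential blow up for Navier-Stokes equations, \emph{Comm. Math. Phys.} 312 (2012).

\bibitem{Tao} T. Tao, Quantitative bounds for critically bounded solutions to the Navier-Stokes equations, arXiv:1908.04958.

\end{thebibliography}
\end{document}
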